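\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
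\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[Proper proximality and solidity in $\SL_3(\R)$]{Proper proximality and solidity for discrete subgroups of $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ding, Kunnawalkam Elayavalli and Peterson proved that if $\Gamma$ is biexact, then every von Neumann subalgebra of $L\Gamma$ is properly proximal or has an amenable summand. We extend this dichotomy to a larger class of groups, which contains $\SL_3(\Z)$. For a discrete subgroup $\Gamma$ of $\SL_3(\R)$, we show that the dichotomy holds if and only if $L\Gamma$ is solid, and if and only if $\Gamma$ does not contain $\Z \times \F_2$. In particular, $L(\SL_3(\Z))$ is a solid, and hence prime, II$_1$ factor, and the von Neumann algebra of a nonamenable inner amenable group does not embed into it. The proof combines an entropy argument for quasi-invariant measures on the projective plane with a Hilbert-Schmidt estimate for representations whose spectral measure has full dimension.
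\end{abstract}

\maketitle

\section{Introduction}

A finite von Neumann algebra is solid if each of its diffuse subalgebras has amenable relative commutant. Ozawa \cite{Oz04} discovered this property and established it for the von Neumann algebras of hyperbolic groups. His argument applies to all biexact groups \cite[Chapter 15]{BrOz08}, that is, to groups $\Gamma$ whose left action on the spectrum of
\[
\bS(\Gamma) = \{ f \in \ell^\infty\Gamma \mid f - f(\,\cdot\, t) \in c_0\Gamma {\rm \ for \ all \ } t \in \Gamma \}
\]
is topologically amenable. Boutonnet, Ioana and Peterson \cite{BoIoPe21} called a group properly proximal if this action merely has no invariant probability measure. This is a much weaker condition, and it holds for lattices in noncompact simple Lie groups of any rank.

Ding, Kunnawalkam Elayavalli and Peterson defined proper proximality for finite von Neumann algebras and proved the following dichotomy \cite[Theorem 1.1]{DKP23}: when $\Gamma$ is biexact, a von Neumann subalgebra of $L\Gamma$ without amenable summand is properly proximal. This answered a question of Popa about embeddings of inner amenable groups. Ding and Peterson \cite{DiPe23} then obtained the dichotomy for all biexact finite von Neumann algebras, and for $q$-Gaussian algebras on infinitely many variables. Relative versions, for groups that are biexact relative to almost malnormal subgroups, appear in \cite{DiKE24}. Very recently, Wang \cite{Wa26} used wreath products to construct groups that are not biexact and have solid von Neumann algebras.

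None of these results applies to lattices in simple Lie groups of higher rank. Such lattices are not biexact, by Sako's theorem \cite{Sa09}, and neither are their von Neumann algebras \cite{DiPe23}. For $n \geq 4$ the group $\SL_n(\Z)$ contains $\Z \times \F_2$, which rules out both solidity and the dichotomy. The case $n = 3$ has remained open; see \cite{BaRa21} for partial results on the related Akemann-Ostrand property. Irreducible lattices in products of rank one groups give prime factors \cite{DHI19}, but to our knowledge even the primeness of $L(\SL_3(\Z))$ was not known. Our main result says that in $\SL_3(\R)$ the subgroup $\Z \times \F_2$ is the only obstruction.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a discrete subgroup of $\SL_3(\R)$. The following conditions are equivalent:
\begin{enumerate}
\item\label{item:dich} Every von Neumann subalgebra of $L\Gamma$ is properly proximal or has an amenable summand.
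\item\label{item:solid} $L\Gamma$ is solid.
\item\label{item:noprod} $\Gamma$ has no subgroup isomorphic to $\Z \times \F_2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:sl3}
For $n \geq 2$, conditions (\ref{item:dich}) and (\ref{item:solid}) hold for $\Gamma = \SL_n(\Z)$ if and only if $n \leq 3$. In particular, $L(\SL_3(\Z))$ is prime, and it does not contain the von Neumann algebra of any nonamenable inner amenable group.
\end{cor}

Biexactness means that $\bS(\Gamma) \rtimes_r \Gamma$ is nuclear. We replace nuclearity by an inequality for almost central states on this $C^*$-algebra, and we call an exact group that satisfies it tame (Definition~\ref{defn:tame}). Theorem~\ref{thm:main} is deduced from the next result, which also contains \cite[Theorem 1.1]{DKP23}.

\begin{thm}\label{thm:tame}
If $\Gamma$ is tame, then $L\Gamma$ is solid, and for each von Neumann subalgebra $P \subset L\Gamma$ without amenable summand the inclusion $P \subset L\Gamma$ is properly proximal. Biexact groups are tame, and so are all discrete subgroups of $\SL_3(\R)$ that do not contain $\Z \times \F_2$.
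\end{thm}

As in \cite{BoIoPe21}, we map pieces of the boundary of $\Gamma < \SL_3(\R)$ to the projective plane or its dual. The action on the plane need not be amenable, and we have to study arbitrary quasi-invariant measures on it. In Section~\ref{sec:measures} we show that a non-atomic one either carries an equivariant field of measures on flags, which gives amenability, or has dimension two along a sequence of scales. This is in the spirit of Bourgain's projection theorem \cite{Bo10} and of the rigidity of stationary measures on surfaces \cite{BrRH17}, but uses neither. The tools are sceneries of measures, as studied by Furstenberg and Hochman (see \cite{Ho10}), and the second derivative of entropy under Gaussian smoothing (see \cite{PaPa09}).

Dimension two is treated in Section~\ref{sec:full}. There the complete metric approximation property of ${\rm PSL}_2(\R)$ \cite{dCHa85} lets us restrict attention to group elements at points where they are nearly conformal. This use of an approximation property to produce central states goes back to Ozawa and Popa \cite{OzPo10}. We then obtain a bound with subexponential loss from an $L^2$ count of tubes in the manner of C\'ordoba \cite{Co77}, and remove the loss by taking powers, as in \cite{CoHaHo88}. Discreteness enters only through a comparison of sums with integrals, so cusps cause no difficulty.

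We do not decide whether $\SL_3(\Z)$ has the Akemann-Ostrand property, or whether $L({\rm PSL}_n(\Z))$ is prime for $n \geq 4$.

\section{Preliminaries}

\subsection{Proper proximality}\label{subs:prox}
All groups denoted by $\Gamma$ are countable, and von Neumann subalgebras are unital. For a tracial von Neumann algebra $(M, \tau)$, let $\mathbb K^{\infty, 1}(M)$ be the closure of the compact operators in $\B(L^2M)$ for the norm of operators from $M$ to $L^1M$. Following \cite{DKP23}, put
\[
\bS(M) = \{ T \in \B(L^2M) \mid [T, JxJ] \in \mathbb K^{\infty, 1}(M) {\rm \ for \ all \ } x \in M \}.
\]
This is a norm closed operator system and an $M$-bimodule. An inclusion $P \subset M$ is properly proximal if no $P$-central state on $\bS(M)$ is normal on $M$, and $M$ is properly proximal if $M \subset M$ is. We use three facts from \cite[Section 6]{DKP23}.
\begin{enumerate}[(P1)]
\item If $P \subset M$ is properly proximal, then so is $P$ (Remark 6.3).
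\item We have $\bS(\Gamma) \rtimes_r \Gamma \subset \bS(L\Gamma)$, and $\Gamma$ is properly proximal if and only if $L\Gamma$ is (Theorem 6.4 and its proof).
\item If $A \subset M$ is diffuse, then there is an $(A' \cap M)$-central state on $\bS(M)$ that restricts to $\tau$ on $M$. (Apply Theorem 6.8 to a limit of the vector states given by a weakly null sequence of unitaries in $A$.)
\end{enumerate}
Inner amenable groups are not properly proximal \cite[Proposition 4.11]{BoIoPe21}.

\subsection{The projective plane}
We write $G = \SL_3(\R)$, with Haar measure $dg$. The singular values of $g \in G$ are $\sigma_1(g) \geq \sigma_2(g) \geq \sigma_3(g)$. The function $\ell = \log(\sigma_1/\sigma_3)$ is proper, symmetric and subadditive, and we put $G_R = \{ g \in G \mid \ell(g) \leq R \}$.

Let $Y = \mathbb P(\R^3)$, with the round metric and the rotation invariant probability measure $dy$. In expressions such as $|gy|$, the point $y$ stands for a unit vector on it. The Jacobian of $g$ at $y$ is $|gy|^{-3}$. We denote by $\cF$ the space of flags, that is, pairs consisting of a point of $Y$ and a projective line through it. Closed balls are denoted by $B(y, \rho)$.

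If $\Gamma < G$ is discrete and $S < G$ is closed and amenable, then the action of $\Gamma$ on $G/S$ is amenable. Thus the full and reduced crossed products of $C_0(G/S)$ by $\Gamma$ agree and are nuclear \cite{AnRe00}. This applies to $\cF$, and in particular $\Gamma$ is exact.

\section{Tame groups and properly proximal von Neumann algebras}

By a $C^*_\lambda\Gamma$-algebra we mean a unital $C^*$-algebra $\cB$ with a unital $*$-homomorphism $C^*_\lambda\Gamma \to \cB$, which we omit from the notation. For a tuple $x = (x_1, \ldots, x_k)$ of contractions in $C^*_\lambda\Gamma$ and a state $\varphi$ on $\cB$, set
\[
\gamma(x) = \Big\| \frac1k \sum_{i = 1}^k x_i \otimes \overline{x_i} \Big\|_{\min}, \qquad
\partial(x, \varphi) = \frac1k \sum_{i = 1}^k \| \varphi(x_i^* \, \cdot \, x_i) - \varphi \|.
\]
Here $\gamma(x)$ is computed in $C^*_\lambda\Gamma$. We use the same notation $\gamma$ for tuples in other $C^*$-algebras. The role of such tensors in the theory of injectivity is due to Connes, Haagerup and Pisier; see \cite{Ha85, Pi20}.

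\begin{defn}\label{defn:tame}
A $C^*_\lambda\Gamma$-algebra $\cB$ is tame if
\begin{equation}\label{eq:tame}
1 - \gamma(x) \leq 4 \, \partial(x, \varphi)
\end{equation}
for all tuples $x$ of contractions in $C^*_\lambda\Gamma$ and all states $\varphi$ on $\cB$. The group $\Gamma$ is tame if it is exact and $\bS(\Gamma) \rtimes_r \Gamma$ is tame.
\end{defn}

\begin{lem}\label{lem:perm}
Let $\cB$ be a $C^*_\lambda\Gamma$-algebra. Each of the following conditions implies that $\cB$ is tame.
\begin{enumerate}
\item\label{item:ucp} There are a tame algebra $\cB_0$ and a u.c.p.\ map $\Theta: \cB_0 \to \cB$ that intertwines the two homomorphisms from $C^*_\lambda\Gamma$.
\item\label{item:std} $\cB$ is a von Neumann algebra, and in its standard form we have $\| \frac1k \sum_i x_i J x_i J \| \leq \gamma(x)^{1/2}$ for all tuples $x$ of contractions in $C^*_\lambda\Gamma$.
\item\label{item:nuc} $\cB$ is nuclear.
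\item\label{item:summand} For each nonzero cyclic representation $\pi$ of $\cB$, the algebra $\pi(\cB)''$ has a nonzero tame direct summand.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{item:ucp}) The map $\Theta$ is $C^*_\lambda\Gamma$-bimodular, so $\partial(x, \varphi \circ \Theta) \leq \partial(x, \varphi)$.

(\ref{item:std}) We have $\partial(x, \varphi) = \sup \varphi( \frac1k \sum_i (x_i^* T_i x_i - T_i) )$, where $(T_i)_i$ ranges over the ultraweakly compact convex set of tuples of self-adjoint contractions in $\cB$. A self-adjoint element has the same infimum over normal states as over all states. By the minimax theorem, it therefore suffices to prove (\ref{eq:tame}) for normal $\varphi$.

Let $\xi$ be the vector in the positive cone that implements $\varphi$. Fix $i$ and put $d = \| \varphi(x_i^* \, \cdot \, x_i) - \varphi \|$. The vector $\eta = x_i J x_i J \xi$ is also in the positive cone, and its vector functional $\omega_\eta$ on $\cB$ is dominated by $\varphi(x_i^* \, \cdot \, x_i)$. The difference has norm
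\[
\langle x_i^* x_i J(1 - x_i^* x_i)J \xi, \xi \rangle \leq 1 - \varphi(x_i^* x_i) \leq d.
\]
Hence $\| \omega_\eta - \varphi \| \leq 2d$. This gives $\| \eta \|^2 \geq 1 - 2d$, and the Powers-St{\o}rmer inequality \cite[Lemma 2.10]{Ha75} gives $\| \xi - \eta \|^2 \leq 2d$. Thus $\langle \eta, \xi \rangle \geq 1 - 2d$. Averaging over $i$, we get $\gamma(x)^{1/2} \geq 1 - 2\partial(x, \varphi)$, and (\ref{eq:tame}) follows since $1 - \gamma(x) \leq 2(1 - \gamma(x)^{1/2})$.

(\ref{item:nuc}) Nuclearity gives $\| \frac1k \sum_i x_i J x_i J \| \leq \gamma(x) \leq \gamma(x)^{1/2}$ in the standard form of $\cB^{**}$. So $\cB^{**}$ is tame. A state on $\cB$ and its normal extension have the same value of $\partial$, so $\cB$ is tame.

(\ref{item:summand}) Let $\pi$ be the GNS representation of $\varphi$. By maximality, there are central projections $z_j \in \pi(\cB)''$ with sum $1$ such that each $\pi(\cB)'' z_j$ is tame. If $\varphi_j$ is the normalized restriction of $\varphi$ to this summand, then $\partial(x, \varphi) = \sum_j \varphi(z_j) \partial(x, \varphi_j)$.
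\end{proof}

By (\ref{item:nuc}), biexact groups are tame. We record another consequence.

\begin{lem}\label{lem:flag}
Let $\Gamma < G$ be discrete and let $\cB$ be a $C^*_\lambda\Gamma$-algebra, on which $\Gamma$ acts by conjugation. If there is an equivariant u.c.p.\ map $C(\cF) \to \cB$, then $\cB$ is tame.
\end{lem}
\begin{proof}
The map extends to a u.c.p.\ map on the full crossed product $C(\cF) \rtimes \Gamma$ that fixes the group elements. This crossed product equals the reduced one and is nuclear, so Lemma~\ref{lem:perm} applies.
\end{proof}

\begin{prop}\label{prop:dich}
Let $\Gamma$ be tame and let $P \subset L\Gamma$ be a von Neumann subalgebra. Suppose that $\varphi$ is a $P$-central state on $\bS(L\Gamma)$ that is normal on $L\Gamma$, and let $z \in \mathcal Z(P)$ be the support of $\varphi_{|P}$. Then $Pz$ is amenable.
\end{prop}
\begin{proof}
Suppose not. By \cite[Lemma 2.2]{Ha85}, there are a nonzero projection $p \in \mathcal Z(P)z$ and a tuple $u = (u_1, \ldots, u_k)$ of unitaries in $Pp$ with $\gamma(u) < 1$. After replacing $\varphi$ by $\varphi(p \, \cdot \, p)/\varphi(p)$, we have $\varphi(u_i^* \, \cdot \, u_i) = \varphi$ for each $i$.

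Regard $L\Gamma$ as a summand of $(C^*_\lambda\Gamma)^{**}$. Since $C^*_\lambda\Gamma$ is exact, it is locally reflexive \cite[Chapter 9]{BrOz08}. So there is a net of contractive completely positive maps $\theta_\alpha$ from ${\rm span}\{1, u_i, u_i^* \mid i \leq k\}$ to $C^*_\lambda\Gamma$ with $\theta_\alpha(u_i) \to u_i$ ultraweakly. Passing to convex combinations, we may assume that $\| \theta_\alpha(u_i) - u_i \|_2 \to 0$. The tuples $x_\alpha = (\theta_\alpha(u_i))_i$ satisfy $\gamma(x_\alpha) \leq \gamma(u)$.

Extend $\varphi$ to a state on $\B(\ell^2\Gamma)$, and let $\psi$ be its restriction to $\bS(\Gamma) \rtimes_r \Gamma$. By (P2), the Cauchy-Schwarz inequality and normality on $L\Gamma$,
\[
\partial(x_\alpha, \psi) \leq \frac2k \sum_{i = 1}^k \varphi( | \theta_\alpha(u_i) - u_i |^2 )^{1/2} \to 0.
\]
This contradicts (\ref{eq:tame}).
\end{proof}

\section{Quasi-invariant measures on the projective plane}\label{sec:measures}

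Let $\delta = (\delta_j)_j$ be a sequence of positive numbers tending to $0$. We call a finite measure $\mu$ on $Y$ $\delta$-full if for each $\varepsilon > 0$ we have
\[
\sup_{y \in Y} \mu(B(y, \delta_j)) \leq \delta_j^{2 - \varepsilon} \quad {\rm for \ all \ large \ } j.
\]
By covering a ball with a bounded number of smaller ones, we see that this property is preserved by the action of $G$. It also passes to finite sums, and to measures dominated by a multiple of $\mu$.

\begin{thm}\label{thm:measure}
Let $\Gamma < G$ be countable, and let $\nu$ be a non-atomic $\Gamma$-quasi-invariant probability measure on $Y$. Then there is a Borel set $E$ with $\nu(E) > 0$ for which one of the following holds:
\begin{enumerate}[(a)]
\item\label{item:amen} $E$ is $\Gamma$-invariant, and there is a measurable map $E \to \Prob(\cF)$ that is $\Gamma$-equivariant almost everywhere.
\item\label{item:full} $\nu_{|E}$ is $\delta$-full for some sequence $\delta$.
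\end{enumerate}
\end{thm}

Only countably many lines have positive measure. We take a null line as the line at infinity, and for the rest of this section we regard $\nu$ as a measure on $\R^2$.

\subsection{Sceneries}
Let $\cM$ be the set of Radon measures $\eta$ on $\R^2$ such that $\eta(B(0, 1)) \geq 1$ and $(1 + |x|)^{-4}\eta$ is finite. With the topology of weak convergence of the latter measures, it is a Polish space. Put $\| \eta \|_* = \int (1 + |x|)^{-3} \, d\eta$. The sets $\cM_n = \{ \eta \in \cM \mid \| \eta \|_* \leq n \}$ are compact.

Given a finite measure $\mu$, a point $y$ in its support and $t \in \R$, let $\mu_{y, t} \in \cM$ be the image of $\mu$ under $x \mapsto e^t(x - y)$, normalized to give mass one to $B(0, 1)$. Partition the plane into squares of diameter $e^{-t}$. If $y$ lies in a square $Q$, then $Q \subset B(y, e^{-t})$, while for $\rho \geq 1$ the ball $B(y, \rho e^{-t})$ is covered by $O(\rho^2)$ squares near $Q$. Therefore $\int \mu_{y, t}(B(0, \rho)) \, d\mu(y) \leq C \rho^2 \mu(\R^2)$, and summing over dyadic $\rho$ gives
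\begin{equation}\label{eq:tight}
\int \| \mu_{y, t} \|_* \, d\mu(y) \leq C \mu(\R^2),
\end{equation}
with an absolute constant $C$.

Let $Z$ be a standard Gaussian vector in $\R^2$. For a positive definite matrix $A$, set
\[
F(\eta, A) = - \E \log \int e^{-|A^{1/2}x - Z|^2/2} \, d\eta(x).
\]
Locally uniformly in $A$, the inner integral lies between $e^{-C(1 + |Z|)^2}$ and $C(1 + |Z|)^3 \| \eta \|_*$, and a similar upper bound holds with the exponent $4$. So $F$ is jointly continuous, and
\begin{equation}\label{eq:Fbound}
|F(\eta, A)| \leq C + \log^+ \| \eta \|_*
\end{equation}
locally uniformly in $A$. Rescaling the mass of $\eta$ changes $F$ by a constant, and $F(L_*\eta, A) = F(\eta, L^TAL)$ for invertible $L$. We define
\[
f^\mu_{y, t}(A) = F(\mu_{y, t}, A) - F(\mu_{y, t}, 1).
\]
By (\ref{eq:tight}) and (\ref{eq:Fbound}), the supremum of $|f^\mu_{y, t}|$ over a compact set of matrices is bounded in $L^2(\mu)$, uniformly in $t$.

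\begin{lem}\label{lem:scenery}
Let $\mu$ and $\mu'$ be finite measures on $\R^2$. Let $g \in G$ map $\mu$-almost every point into $\R^2$, and suppose that $g_*\mu \ll \mu'$. Write $L = d_yg$. Then for each $A$, as $t \to \infty$,
\[
f^{\mu'}_{gy, t}(A) - F(\mu_{y, t}, L^TAL) + F(\mu_{y, t}, L^TL) \to 0
\]
in $\mu$-measure.
\end{lem}
\begin{proof}
By the differentiation theorem for Radon measures \cite[Chapter 2]{Ma95}, for $\mu$-almost every $y$ there is $c > 0$ with
\begin{equation}\label{eq:diff}
| g^{-1}_*\mu' - c\mu |(B(y, \rho)) = o( \mu(B(y, \rho)) ) \quad {\rm as \ } \rho \to 0.
\end{equation}
Fix such a $y$. The maps $x \mapsto e^t( g(y + e^{-t}x) - gy )$ and their inverses converge locally uniformly to $L$ and $L^{-1}$. Hence, if $\mu_{y, t} \to \eta$ and $\mu'_{gy, t} \to \eta'$ along a sequence $t \to \infty$, then $\eta'$ is a positive multiple of $L_*\eta$. By compactness, the expression in the statement tends to $0$ along those $t$ for which both sceneries lie in $\cM_n$. By (\ref{eq:tight}) and absolute continuity, the set of $y$ for which one of them is outside $\cM_n$ has small $\mu$-measure for large $n$, uniformly in $t$.
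\end{proof}

\subsection{Convexity of entropy}
Let $\bH$ be the space of positive definite $2 \times 2$ matrices with determinant one. It is a hyperbolic plane, whose geodesics are the curves $s \mapsto a^T \diag(e^{2s}, e^{-2s}) a$ with $|\det a| = 1$. We take $s$ as arclength.

Let $\mu$ be a compactly supported probability measure, and let $X$ be a random vector with law $\mu$, independent of $Z$. For positive definite $A$, let $H(A)$ be the differential entropy of $A^{1/2}X + Z$. Let $\Sigma(A)$ be the conditional covariance matrix of $A^{1/2}X$ given $A^{1/2}X + Z$, and let $\Sigma^0(A)$ be its traceless part, measured in the Hilbert-Schmidt norm. Directly from the definitions,
\begin{equation}\label{eq:fH}
\int f^\mu_{y, t}(A) \, d\mu(y) = H(e^{2t}A) - H(e^{2t}).
\end{equation}

\begin{lem}\label{lem:entropy}
We have $\frac{d}{dt} H(e^{2t}) = \E \Tr \Sigma(e^{2t})$. The function $H_N(A) = \frac1N \int_0^N H(e^{2t}A) \, dt$ on $\bH$ is $1$-Lipschitz, its second derivative along each geodesic is at least $-2/N$, and
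\[
\Big| \Delta H_N(A) - \frac4N \int_0^N \E |\Sigma^0(e^{2t}A)|^2 \, dt \Big| \leq \frac4N.
\]
\end{lem}
\begin{proof}
Fix $a$, and consider $A = a^T \diag(e^{2u}, e^{2v}) a$. Put $\alpha_1 = e^{-2u}$ and $\alpha_2 = e^{-2v}$. Let $p$ be the density of $aX + (\sqrt{\alpha_1} Z_1, \sqrt{\alpha_2} Z_2)$ and let $S$ be its entropy, so that $H = S + u + v$. Write $q = \log p$, with subscripts for spatial derivatives. In a suitable orthonormal basis, $\Sigma_{ij}$ is the value of $\delta_{ij} + \sqrt{\alpha_i\alpha_j} \, q_{ij}$ at the observed point.

The function $p$ satisfies $\partial_{\alpha_i} p = \frac12 p_{ii}$. It has Gaussian decay and the derivatives of $q$ grow polynomially, so we may integrate by parts freely. We get $\partial_{\alpha_1} S = -\frac12 \int p \, q_{11} = \frac12 \int p \, q_1^2$, and
\begin{align*}
\partial_{\alpha_2} \partial_{\alpha_1} S
&= -\frac14 \int \big( p_{22} \, q_{11} + p \, (q_{22} + q_2^2)_{11} \big) \\
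&= -\frac12 \int p \, ( q_{1122} + q_2 q_{112} + q_{12}^2 )
= -\frac12 \int p \, q_{12}^2.
\end{align*}
It follows that
\[
\partial_u H = \E \Sigma_{11} \in [0, 1], \qquad \partial_v H = \E \Sigma_{22} \in [0, 1], \qquad \partial_u \partial_v H = -2 \, \E \Sigma_{12}^2.
\]
Now put $u = t + s$ and $v = t - s$. Then $|\partial_s H| \leq 1$, $\partial_t H = \E \Tr \Sigma \in [0, 2]$, and $\partial_s^2 H = \partial_t^2 H + 8 \, \E \Sigma_{12}^2$. Integrating in $t$ shows that $\partial_s^2 H_N$ differs from $\frac8N \int_0^N \E \Sigma_{12}^2 \, dt$ by at most $2/N$. The perpendicular geodesic is obtained by rotating the basis through $\pi/4$, which replaces $\Sigma_{12}^2$ by $(\Sigma_{11} - \Sigma_{22})^2/4$. These two quantities have sum $|\Sigma^0|^2/2$.
\end{proof}

\begin{prop}\label{prop:convex}
There is a measurable family $(h_y)_y$ of convex functions on $\bH$ with the following properties.
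\begin{enumerate}
\item\label{item:equiv} Let $g \in \Gamma$ and $L_0 = |\det d_yg|^{-1/2} d_yg$. For almost every $y$, the function $A \mapsto h_{gy}(A) - h_y(L_0^T A L_0)$ is constant.
\item\label{item:flat} Let $E$ be a bounded set of positive measure, and suppose that there is an open disc in $\bH$ on which $h_y$ is constant for each $y \in E$. Then for $\mu = \nu_{|E}/\nu(E)$ there are $A \in \bH$ and $N_j \to \infty$ with
\begin{equation}\label{eq:flat}
\frac1{N_j} \int_0^{N_j} \E |\Sigma^0(e^{2t}A)|^2 \, dt \to 0.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
The functions $(y, A) \mapsto \frac1N \int_0^N f^\nu_{y, t}(A) \, dt$ are bounded in $L^2$ on $\R^2 \times \Omega$ for each compact $\Omega \subset \bH$. Choose $N_j \to \infty$ along which they converge weakly on all these sets, and call the limit $h_y(A)$.

Write $L = d_yg = e^s L_0$. Then
\[
F(\nu_{y, t}, L^TAL) - F(\nu_{y, t}, L^TL) = f^\nu_{y, t + s}(L_0^TAL_0) - f^\nu_{y, t + s}(L_0^TL_0).
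\]
Restrict $y$ to a set on which $L$, $L^{-1}$ and the Radon-Nikodym derivative of $g$ and its reciprocal are bounded. By the $L^2$ bounds, the convergence in Lemma~\ref{lem:scenery}, with $\mu = \mu' = \nu$, then holds in $L^1$, locally in $A$. The bounded shift $s$ disappears when we average over $t \in [0, N_j]$, and the last term above does not depend on $A$. Taking weak limits proves (\ref{item:equiv}).

Now let $E$ be any bounded set of positive measure and let $\mu = \nu_{|E}/\nu(E)$. Apply Lemma~\ref{lem:scenery} to $\mu \ll \nu$ with $g = 1$. Together with (\ref{eq:fH}), it shows that $H_{N_j} - H_{N_j}(1)$ converges weakly to $\int h_y \, d\mu(y)$. By Lemma~\ref{lem:entropy}, the convergence is locally uniform and the limit is convex and $1$-Lipschitz. Such functions form a closed convex subset of $L^2_{\rm loc}(\bH)$. Since $E$ is arbitrary, almost every $h_y$ belongs to this subset.

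In the situation of (\ref{item:flat}), let $\psi \geq 0$ be a nonzero smooth function with compact support in the disc. Then
\[
\int_{\bH} \psi \, \Delta H_{N_j} = \int_{\bH} (\Delta \psi) ( H_{N_j} - H_{N_j}(1) ) \to 0.
\]
By Lemma~\ref{lem:entropy}, along a subsequence, (\ref{eq:flat}) holds for almost every $A$ with $\psi(A) > 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Let $h$ be a convex function on $\bH$ that is not constant on any nonempty open set. In the closed Klein disc, the intersection of the closures of the sets $\{ h \leq c \}$, for $c > \inf h$, is nonempty, compact and convex, and it has empty interior. So it has one or two extreme points. To an extreme point in $\bH$ we assign its visual measure on $\partial\bH$, and to one in $\partial\bH$ its Dirac measure. Averaging gives a probability measure on $\partial\bH$. This construction is Borel, commutes with isometries, and ignores additive constants. A point of $\partial\bH$ is a rank one quadratic form up to scale, and its kernel is a direction in $\R^2$. Thus, if $h_y$ is of this kind for a set of $y$ of positive measure, we obtain a measure on the flags at each such $y$, and (\ref{item:amen}) follows from Proposition~\ref{prop:convex}(\ref{item:equiv}).

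Otherwise, since $\bH$ has a countable base of discs, Proposition~\ref{prop:convex}(\ref{item:flat}) provides $E$, $\mu$, $A$ and $N_j$. After a linear change of coordinates, we may assume that $A = 1$. Let $\Q_j$ be the law of $\mu_{X, t}$, where $t$ is uniform in $[0, N_j]$. By (\ref{eq:tight}), we may assume that $\Q_j$ converges weakly to a probability measure $\Q$ on $\cM$. Put
\[
\Lambda_\eta(z) = \log \int e^{z \cdot x - |x|^2/2} \, d\eta(x).
\]
Then $\Hess \Lambda_\eta(z)$ is continuous in $(\eta, z)$, and $\Sigma(e^{2t}) = \Hess \Lambda_{\mu_{X, t}}(Z)$. By (\ref{eq:flat}) and Fatou's lemma, for $\Q$-almost every $\eta$ the Hessian of $\Lambda_\eta$ is everywhere a scalar matrix. This forces $\Lambda_\eta(z) = \Lambda_1(z_1) + \Lambda_2(z_2)$ with $\Lambda_1''(z_1) = \Lambda_2''(z_2)$, so the Hessian is a constant $c(\eta) \geq 0$. Hence $e^{-|x|^2/2}\eta$ is a multiple of a Gaussian law with covariance $c(\eta)$, which is a point mass if $c(\eta) = 0$. In particular, $\eta$ is a finite measure whenever $c(\eta) < 1$.

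Suppose first that $c(\eta) \geq 1$ almost surely. By Lemma~\ref{lem:entropy} and Fatou's lemma, $\liminf_j H(e^{2N_j})/N_j \geq 2$. Put $d_j(y) = -\frac1{N_j} \log \mu(B(y, e^{-N_j}))$. Keeping only the contribution of $B(X, e^{-N_j})$ to the density of $e^{N_j}X + Z$, we get $H(e^{2N_j}) \leq C + N_j \int d_j \, d\mu$. Thus $\liminf_j \int d_j \, d\mu \geq 2$. On the other hand, $E$ is covered by $O(e^{2N_j})$ squares of diameter $e^{-N_j}$, so $\int e^{N_j(d_j - 2)} \, d\mu \leq C$ and $\int (d_j - 2)_+ \, d\mu \to 0$. It follows that $d_j \to 2$ in $L^1(\mu)$. After passing to a subsequence, Egorov's theorem makes the convergence uniform on a subset of $E$ of positive measure. This subset satisfies (\ref{item:full}) with $\delta_j = e^{-N_j}$.

It remains to treat the case when $q = \Q( \{ \eta {\rm \ is \ finite} \} ) > 0$. For an integer $k \geq 2$, say that $t$ is $k$-isolated at $y$ if
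\[
\nu(B(y, ke^{-t})) \leq (1 + 1/k) \, \nu(B(y, e^{-t}/k)).
\]
Given $k$, choose $\rho$ so large that the open set
\[
U = \{ \eta \in \cM \mid \eta( \{ |x| \leq k^2\rho \} ) < (1 + 1/2k) \, \eta( \{ |x| < \rho \} ) \}
\]
has $\Q(U) > q/2$. If $y$ is a density point of $E$, $t$ is large and $\mu_{y, t} \in U$, then $t - \log(k\rho)$ is $k$-isolated at $y$. So, if $I^k_j(y)$ denotes the set of $t \in [0, N_j]$ that are $k$-isolated at $y$, then
\begin{equation}\label{eq:isolated}
\liminf_j \int \frac{|I^k_j(y)|}{N_j} \, d\nu(y) \geq \frac{q \, \nu(E)}{2} \quad {\rm for \ all \ } k.
\end{equation}

Let $\beta_{y, t} \in \Prob(\cF)$ be the law of the flag $(y, \overline{yy'})$, where $y'$ is distributed according to the normalized restriction of $\nu$ to $B(y, e^{-t})$. This makes sense because $\nu$ has no atoms. After passing to a subsequence, for each $k$ the fields of measures $y \mapsto \frac1{N_j} \int_{I^k_j(y)} \beta_{y, t} \, dt$ converge weak$^*$ in $L^1(\nu, C(\cF))^*$ to a field of positive measures $m^k_y$. These decrease with $k$, and by (\ref{eq:isolated}) their limit $m_y$ is nonzero on a set of positive measure.

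Fix $g \in \Gamma$ and $k$. For almost every $y$, (\ref{eq:diff}) holds with $\mu = \mu' = \nu$. If $k'$ and $t$ are large, then the preimages under $g$ of all balls about $gy$ with radius between $e^{-t}/k$ and $ke^{-t}$ lie between $B(y, e^{-t}/k')$ and $B(y, k'e^{-t})$. We may therefore choose $k'$, depending on $y$, so that every large $t$ that is $k'$-isolated at $y$ is $k$-isolated at $gy$ and satisfies $\| g\beta_{y, t} - \beta_{gy, t} \| \leq 1/k$. For $f \in C(\cF)$ with $0 \leq f \leq 1$, this gives
\[
(gm_y)(f) \leq (gm^{k'}_y)(f) \leq m^k_{gy}(f) + 1/k
\]
almost everywhere. Letting $k \to \infty$ we get $gm_y \leq m_{gy}$, and equality follows by considering $g^{-1}$. Normalizing $m_y$ on the invariant set where it is nonzero proves (\ref{item:amen}).
\end{proof}

\section{Representations of full dimension}\label{sec:full}

In this section $\Gamma < G$ is discrete and $\cA = C(Y) \rtimes_r \Gamma$. Given a representation $\pi$ of $\cA$ and a vector $\xi$, we let $\nu_\xi$ be the spectral measure of $\xi$ on $Y$, and we call $\xi$ $\delta$-full if $\nu_\xi$ is $\delta$-full. These vectors form a $\Gamma$-invariant subspace. We write $f\xi$ for $\pi(f)\xi$ when $f$ is a bounded Borel function on $Y$.

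\begin{thm}\label{thm:full}
Let $\pi$ be a representation of $\cA$ in which, for some sequence $\delta$, the $\delta$-full vectors are dense. Then $\pi(\cA)''$ is tame.
\end{thm}

\subsection{Framed representations}
For $y \in Y$, let $\bH_y$ be the hyperbolic plane of Euclidean norms on $\R^3/y$ up to scale. Let $o_y \in \bH_y$ be the class of the quotient of the standard norm. The union $\cC = \bigsqcup_y \bH_y$ is a homogeneous space of $G$, and the stabilizer of a point is a compact extension of a solvable group. For $r \in G$, put
\[
d_r(y) = d( r \, o_{r^{-1}y}, o_y ).
\]
This is the conformal distortion of the derivative of $r^{-1}$ at $y$.

By a framed representation we mean a nondegenerate covariant representation of $(C_0(\cC), \Gamma)$. As the action on $\cC$ is amenable, such a representation factors through $C_0(\cC) \rtimes_r \Gamma$. It then gives a representation of $\cA$, which maps to the multiplier algebra.

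\begin{lem}\label{lem:frames}
For each representation $\pi$ of $\cA$ there are a framed representation $\tilde\pi$ and a u.c.p.\ map $\Theta: \tilde\pi(\cA)'' \to \pi(\cA)''$ with $\Theta \circ \tilde\pi = \pi$. If the $\delta$-full vectors are dense for $\pi$, then the $\delta$-full vectors with compact support in $\cC$ are dense for $\tilde\pi$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be the completion of $C_c(\cC)$ to a Hilbert $C(Y)$-module with fibers $L^2(\bH_y)$. If $\pi$ acts on $\cH$, we let $\tilde\pi$ act on $\mathcal E \otimes_{C(Y)} \cH$, with $C_0(\cC)$ acting on the first factor and $\Gamma$ acting diagonally. For $\zeta \in C_c(\cC)$, the measure $\nu_{\zeta \otimes \xi}$ is bounded by a multiple of $\nu_\xi$. This proves the last assertion.

By \cite[Theorem 3.7]{dCHa85}, the Fourier algebra of $\SO_0(2, 1)$ contains a net that converges to $1$ uniformly on compact sets and consists of completely contractive multipliers. Averaging over rotations on both sides, we get continuous functions $m_j$ on $[0, \infty)$, converging to $1$ locally uniformly, with two properties. The kernel $m_j(d(w, w'))$ is a Schur multiplier of norm at most one on the hyperbolic plane. It is also the inner product of the translates to $w$ and $w'$ of two radial square integrable functions $a_j$ and $b_j$.

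The first property shows that $M_j(f\lambda_r) = m_j(d_r) f \lambda_r$ defines a complete contraction of $\cA$. Indeed, in the regular representation on $\ell^2\Gamma$ attached to $y \in Y$, the map $M_j$ is Schur multiplication by
\[
(s, s') \mapsto m_j\big( d( s^{-1}o_{sy}, s'^{-1}o_{s'y} ) \big),
\]
and both points here lie in $\bH_y$.

Centering $a_j$ and $b_j$ at $o_y$ in each fiber gives elements of $\mathcal E$, and hence operators $V_j\xi = a_j \otimes \xi$ and $W_j\xi = b_j \otimes \xi$. By the second property, the normal map $\Theta_j = W_j^*( \, \cdot \, )V_j$ satisfies $\Theta_j \circ \tilde\pi = \pi \circ M_j$. Since $\cA \to \tilde\pi(\cA)$ is a complete quotient map, $\Theta_j$ is completely contractive on $\tilde\pi(\cA)$. By Kaplansky's theorem, it is a complete contraction from $\tilde\pi(\cA)''$ to $\pi(\cA)''$. A point-ultraweak cluster point $\Theta$ of this net satisfies $\Theta \circ \tilde\pi = \pi$. It is unital and completely contractive, hence u.c.p.
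\end{proof}

\subsection{Two estimates on $\SL_3(\R)$}
For $g \in G$ and $y \in Y$, define
\[
\omega_g(y) = \frac{|gy|}{\| g \|} \leq 1, \qquad \phi_g(y) = \omega_g(g^{-1}y)^3 = \frac{1}{\| g \|^3 |g^{-1}y|^3}.
\]
One may think of $\phi_g$ as a bump function on a tube in $Y$. The first lemma gives a partition of unity whose terms are products of a bump in $y$ and a bump in $r^{-1}y$.

\begin{lem}\label{lem:partition}
There is an absolute constant $C$ such that for $R \geq 1$ and $r \in G_R$ there is a function $c_r \geq 0$, supported in $G_{R + 1} \cap rG_{R + 1}$, with $\| c_r \|_{L^2(G)} \leq CR$ and
\[
\int_G c_r(g) \, \phi_g(y) \, \phi_{r^{-1}g}(r^{-1}y) \, dg = 1 \quad {\rm for \ all \ } y \in Y.
\]
\end{lem}
\begin{proof}
For $t > 0$, consider the quadratic form $q_t(v) = |v|^2 + t^2|r^{-1}v|^2$. Write $q_t(v) = \kappa_t^2 |g_t^{-1}v|^2$, with $\kappa_t > 0$ and $g_t \in G$ positive definite. Comparing the extreme values of $q_t$ and of $q_t \circ r$ on the unit sphere shows that $g_t$ and $r^{-1}g_t$ lie in $G_R$. We also have $\| g_t \| = \kappa_t u_t$ and $t \| r^{-1}g_t \| = \kappa_t u_t'$, where
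\[
u_t = (1 + t^2 \| r \|^{-2})^{-1/2}, \qquad u_t' = (1 + t^{-2} \| r^{-1} \|^{-2})^{-1/2}.
\]
Put $\Psi_g(y) = \phi_g(y) \phi_{r^{-1}g}(r^{-1}y)$, so that
\[
\Psi_g(y) = \frac{|r^{-1}y|^3}{\| g \|^3 \| r^{-1}g \|^3 |g^{-1}y|^6}.
\]
Then $(u_tu_t')^3 \Psi_{g_t}(y) = t^3 |r^{-1}y|^3 (1 + t^2|r^{-1}y|^2)^{-3}$. Its integral against $dt/t$ is an absolute constant $c_0 > 0$. Moreover $\int_0^\infty (u_tu_t')^3 \, dt/t \leq \ell(r) + 1$, since $u_t \leq \min(1, \| r \|/t)$ and $u_t' \leq \min(1, t \| r^{-1} \|)$.

By rotation invariance and homogeneity, $\int_{G_1} |h^{-1}v|^{-6} \, dh = c_1 |v|^{-6}$ for a constant $c_1 > 0$. Therefore
\[
\Psi_{g_t} = \int_{G_1} k_t(h) \Psi_{g_th} \, dh, \qquad k_t(h) = \frac{\| g_th \|^3 \| r^{-1}g_th \|^3}{c_1 \| g_t \|^3 \| r^{-1}g_t \|^3} \leq C.
\]
Extend $k_t$ by zero outside $G_1$, and put $c_r(g) = c_0^{-1} \int_0^\infty (u_tu_t')^3 k_t(g_t^{-1}g) \, dt/t$. The norm bound follows from Minkowski's inequality.
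\end{proof}

For $c > 0$ and $g, g' \in G$, let
\[
\Omega_c(g, g') = \{ y \in Y \mid d( g^{-1}o_{gy}, g'^{-1}o_{g'y} ) \leq c \},
\]
and set
\[
\Phi_c(g, g') = ( \| g \| \| g' \| )^{-3/2} \int_{\Omega_c(g, g')} \big( \omega_g(y) \omega_{g'}(y) \big)^{3/2} \, dy.
\]

\begin{lem}\label{lem:volume}
For $R \geq 1$ we have $\int_{G_R} \int_{G_R} \Phi_c(g, g')^2 \, dg \, dg' \leq CR^5$, where $C$ depends only on $c$.
\end{lem}
\begin{proof}
Write $\sigma_i = \sigma_i(g)$ and $\kappa = \sigma_3/\sigma_2$, and let $p$ be a right singular vector of $g$ for $\sigma_3$, of unit length. Use primes for the corresponding data of $g'$.

The dual of $\R^3/y$ is the space $y^\perp$ of linear forms that vanish on $y$. The point $g^{-1}o_{gy}$ corresponds to the norm
\[
N_g(\lambda) = |\lambda \circ g^{-1}| \, |gy|^{-1/2}, \qquad \lambda \in y^\perp.
\]
Since $\det g = 1$, this norm induces the same area form on $y^\perp$ as the standard one. So $N_{g'} \leq CN_g$ when $y \in \Omega_c(g, g')$.

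Choose a unit form $\lambda$ that vanishes on $y$ and on $p$. Then $|\lambda \circ g^{-1}| \leq 1/\sigma_2$, while $|\lambda \circ g'^{-1}| \geq |\lambda(p')|/\sigma_3'$. Using $\sigma_1\sigma_2\sigma_3 = 1$, we get
\[
N_g(\lambda) \leq (\kappa/\omega_g(y))^{1/2}, \qquad N_{g'}(\lambda) \geq |\lambda(p')| \, \kappa'^{-1/2}.
\]
As $|\det(y, p, p')| \leq |\lambda(p')|$, it follows that on $\Omega_c(g, g')$ we have
\[
(\omega_g(y)\omega_{g'}(y))^{3/2} \leq \omega_g(y) \leq \min\Big( 1, \frac{C\kappa\kappa'}{\det(y, p, p')^2} \Big).
\]
The variable $|\det(y, p, p')|$ is uniformly distributed in $[0, |p \wedge p'|]$. Integrating in $y$ and squaring gives
\[
\Phi_c(g, g')^2 \leq C \sigma_1^{-3} \sigma_1'^{-3} \min\Big( 1, \frac{\kappa\kappa'}{|p \wedge p'|^2} \Big).
\]
Multiplying $g'$ on the right by a random rotation makes $p'$ uniform on the sphere. The average of the minimum is then at most $C\kappa\kappa'(1 + \log(1/\kappa\kappa')) \leq CR\kappa\kappa'$. Finally, the density of Haar measure with respect to $d\log\sigma_1 \, d\log\sigma_2$ is at most $C(\sigma_1/\sigma_3)^2$, and $\sigma_1^{-3} \kappa \, (\sigma_1/\sigma_3)^2 = 1$. Hence $\int_{G_R} \sigma_1^{-3}\kappa \, dg \leq CR^2$, which finishes the proof.
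\end{proof}

\subsection{The Hilbert-Schmidt bound}

\begin{prop}\label{prop:HS}
There is an absolute constant $C_0$ with the following property. Let $\pi$ be a framed representation, and let $\xi$ be a vector with compact support in $\cC$. Let $R, D \geq 1$, and suppose that
\begin{equation}\label{eq:frostman}
\nu_\xi(B(y, \rho)) \leq D\rho^2 \quad {\rm for \ all \ } y \in Y {\rm \ and \ } \rho \geq e^{-C_0R}.
\end{equation}
Then each finite family $(b_w)_w$ in $\pi(\cA)'$ satisfies
\[
\sum_w \sum_{r \in \Gamma \cap G_R} | \langle \pi(r)\xi, b_w\xi \rangle |^2 \leq C D^2 R^7 \Big\| \sum_w b_w \otimes \overline{b_w} \Big\|_{\min},
\]
where $C$ depends only on $\Gamma$ and on the support of $\xi$.
\end{prop}
\begin{proof}
Put $\xi_g = \phi_g\xi$ for $g \in G_{R + 1}$, and $\xi_g = 0$ otherwise. Let $b \in \pi(\cA)'$. By Lemma~\ref{lem:partition}, for $r \in \Gamma \cap G_R$ we have $\langle \pi(r)\xi, b\xi \rangle = \int_G c_r(g) \langle \pi(r)\xi_{r^{-1}g}, b\xi_g \rangle \, dg$. So by the Cauchy-Schwarz inequality,
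\begin{equation}\label{eq:CS}
\sum_{r \in \Gamma \cap G_R} | \langle \pi(r)\xi, b\xi \rangle |^2 \leq CR^2 I(b), \qquad I(b) = \int_G \sum_{r \in \Gamma} | \langle \pi(r)\xi_{r^{-1}g}, b\xi_g \rangle |^2 \, dg.
\end{equation}
Consider the positive finite rank operators
\[
T_g = \sum_{r \in \Gamma} \langle \, \cdot \, , \pi(r)\xi_{r^{-1}g} \rangle \, \pi(r)\xi_{r^{-1}g}.
\]
Since $b$ commutes with $\pi(\Gamma)$, unfolding over a fundamental domain gives $I(b) = \int_{\Gamma \backslash G} \Tr(bT_gb^*T_g) \, dg$. The map $T \mapsto \sum_w b_wTb_w^*$ on Hilbert-Schmidt operators has norm $\| \sum_w b_w \otimes \overline{b_w} \|_{\min}$. Hence
\begin{equation}\label{eq:HS}
\sum_w I(b_w) \leq \Big\| \sum_w b_w \otimes \overline{b_w} \Big\|_{\min} I(1).
\end{equation}

It remains to show that $I(1) \leq CD^2R^5$. Choose $c$ so that $\xi$ is supported within distance $c/2$ of the section $y \mapsto o_y$. Then $\langle f\pi(r)\xi, \xi \rangle = 0$ whenever $f$ is supported in $\{ d_r > c \}$. Fix $r \in \Gamma$ and $g \in G$ such that both $g$ and $g' = r^{-1}g$ lie in $G_{R + 1}$. We claim that
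\begin{equation}\label{eq:herz}
| \langle \pi(r)\xi_{g'}, \xi_g \rangle | \leq CD \, \Phi_{c + 1}(g, g').
\end{equation}

Let $J(y) = |r^{-1}y|^{-3}$ be the Jacobian of $r^{-1}$, and let $\Psi(y) = \phi_g(y)\phi_{g'}(r^{-1}y)$. Since $\ell(r) \leq 2R + 2$, the functions $\log\Psi$, $\log J$ and $d_r$ have Lipschitz constants $e^{O(R)}$, and $J \geq e^{-O(R)}$, with absolute implied constants. We may therefore take $\rho = e^{-C_1R}$, with $C_1$ absolute, so that each of these three functions varies by at most $1$ on each ball of radius $\rho$. We choose $C_0$ so that $\rho \min(1, J^{1/2}) \geq e^{-C_0R}$ everywhere.

Partition $Y$ into Borel sets $Q$ of diameter at most $\rho$ and measure at least $\rho^2/C$. Only those $Q$ that contain a point $y$ with $d_r(y) \leq c$ contribute to the inner product. For such $Q$, the derivative of $r^{-1}$ has norm at most $CJ(y)^{1/2}$ on $B(y, \rho)$. So $r^{-1}Q$ lies in a ball of radius $C\rho J(y)^{1/2}$, and (\ref{eq:frostman}) gives
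\[
| \langle 1_Q \Psi \pi(r)\xi, \xi \rangle | \leq \sup_Q \Psi \cdot \nu_\xi(Q)^{1/2} \nu_\xi(r^{-1}Q)^{1/2} \leq CD \int_Q \Psi J^{1/2} \, dy.
\]
Summing over $Q$, we bound the left side of (\ref{eq:herz}) by $CD \int_{\{ d_r \leq c + 1 \}} \Psi J^{1/2} \, dy$. Substitute $y = gy_0$, so that $r^{-1}y = g'y_0$. The domain becomes $\Omega_{c + 1}(g, g')$, the function $\Psi$ becomes $(\omega_g\omega_{g'})^3$, and $J^{1/2} \, dy$ becomes $(|gy_0| |g'y_0|)^{-3/2} \, dy_0$. This proves (\ref{eq:herz}).

There is $c'$, depending only on $c$, such that $\Phi_{c + 1}(g, g') \leq C\Phi_{c'}(g, hg')$ for all $h \in G_1$. Since $\Gamma$ is discrete, there is a neighborhood $O \subset G_1$ of the identity whose right translates by $\Gamma$ are disjoint. For fixed $g$, the sets $Or^{-1}g$ are then disjoint, and so
\[
I(1) \leq CD^2 \int_{G_{R + 2}} \int_{G_{R + 2}} \Phi_{c'}(g, g')^2 \, dg' \, dg \leq CD^2R^5
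\]
by Lemma~\ref{lem:volume}. Combining this with (\ref{eq:CS}) and (\ref{eq:HS}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By Lemmas~\ref{lem:frames} and \ref{lem:perm}(\ref{item:ucp}), we may assume that $\pi$ is framed and that the compactly supported $\delta$-full vectors are dense. These properties pass to multiples of $\pi$, so we may also assume that $\pi$ contains the standard representation of $\pi(\cA)''$.

We verify the hypothesis of Lemma~\ref{lem:perm}(\ref{item:std}). By norm approximation, it suffices to consider contractions $x_1, \ldots, x_k \in \C\Gamma$. Choose $R_0 \geq 1$ so that they are supported in $G_{R_0}$. Let $b_i \in \pi(\cA)'$ be equal to $J\pi(x_i)J$ on the standard subrepresentation and to $0$ on its complement. Then $\gamma(b) \leq \gamma(x)$. We must show that $S = \frac1k \sum_i \pi(x_i)b_i$ satisfies $\| S \|^2 \leq \gamma(x)$.

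Expanding the product, we have $(S^*S)^n = k^{-2n} \sum_w \pi(x_w)b_w$, where $w$ ranges over $\{ 1, \ldots, k \}^{2n}$,
\[
x_w = x_{w_1}^* x_{w_2} \cdots x_{w_{2n - 1}}^* x_{w_{2n}},
\]
and $b_w$ is defined in the same way. Each $x_w$ is supported in $G_R$ with $R = 2nR_0$, and $\| x_w \|_2 \leq 1$. Also $k^{-2n} \| \sum_w b_w \otimes \overline{b_w} \|_{\min} \leq \gamma(x)^{2n}$.

Let $\xi$ be $\delta$-full and compactly supported, and take $n = n_j = \lfloor \log(1/\delta_j)/(2C_0R_0) \rfloor$. Then $e^{-C_0R} \geq \delta_j$. Covering a ball of radius $\rho \geq \delta_j$ by $O(\rho^2/\delta_j^2)$ balls of radius $\delta_j$ shows that (\ref{eq:frostman}) holds with $D = e^{o(n_j)}$. By the Cauchy-Schwarz inequality and Proposition~\ref{prop:HS},
\[
\langle (S^*S)^{n_j}\xi, \xi \rangle
\leq \Big( k^{-2n_j} \sum_w \sum_{r \in \Gamma \cap G_R} | \langle \pi(r)\xi, b_w^*\xi \rangle |^2 \Big)^{1/2}
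\leq e^{o(n_j)} \gamma(x)^{n_j}.
\]
So the spectral measure of $S^*S$ at $\xi$ is supported in $[0, \gamma(x)]$. Such vectors $\xi$ are dense, and hence $\| S \|^2 \leq \gamma(x)$.
\end{proof}

\section{Discrete subgroups of $\SL_3(\R)$}

Throughout this section, until the proofs of the results in the introduction, $\Gamma < G$ is discrete and does not contain $\Z \times \F_2$. For $s \in \Gamma$, put
\[
\theta(s) = \frac{\log(\sigma_1(s)/\sigma_2(s))}{\ell(s)} \in [0, 1],
\]
with $\theta(s) = 1/2$ if $\ell(s) = 0$. Multiplying $s$ on either side by a fixed element changes each $\log\sigma_i(s)$ by a bounded amount. Thus $\theta$ belongs to $\bS(\Gamma)$ and is left invariant modulo $c_0\Gamma$. The same holds for $\chi = \min(1, \max(0, 4\theta - 1))$. Let $W$ be the set of characters of $\bS(\Gamma)$ that vanish on $c_0\Gamma$ and take a value at least $1/2$ on $\theta$. This is a compact $\Gamma$-space on which $\chi = 1$.

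We will use the following observation several times. Suppose that $(\beta_s)_s$ are probability measures on a compact metric space, and that $\beta_{st} \leq C_t\beta_s$ for all $s, t \in \Gamma$. If $\beta_s$ concentrates near a point, depending on $s$, along some sequence, then $\beta_{st} - \beta_s \to 0$ weakly along that sequence.

As $s \to \infty$ in the support of $\chi$, we have $\sigma_1(s)/\sigma_2(s) \to \infty$, so the image of $dy$ under $s$ concentrates. Hence, for $f \in C(Y)$, the function $s \mapsto \chi(s)\int f(sy) \, dy$ belongs to $\bS(\Gamma)$. Restricting it to $W$ defines an equivariant unital $*$-homomorphism
\begin{equation}\label{eq:boundarymap}
C(Y) \to C(W).
\end{equation}

The next lemma deals with atoms, and it is the only place where the assumption on $\Z \times \F_2$ is used.

\begin{lem}\label{lem:atoms}
For each $\Gamma$-orbit $\mathcal O \subset Y$ there are u.c.p.\ maps $\Theta_y: C(\cF) \to C(W)$, for $y \in \mathcal O$, such that $\Theta_{hy}(h \cdot f) = h \cdot \Theta_y(f)$ for all $h \in \Gamma$.
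\end{lem}
\begin{proof}
If the stabilizer $\Gamma_y$ is amenable, it fixes a probability measure on $\cF$, and the translates of this measure give the required maps. So assume that $\Gamma_y$ is nonamenable. By the Tits alternative, it contains a free group $\langle h_1, h_2 \rangle$.

For $s \in \Gamma$, let $\varsigma_1 \geq \varsigma_2$ be the singular values of the composition of $s$ with the quotient map $\R^3 \to \R^3/y$. Put
\[
a(s) = \min\{ \log(\sigma_1/\sigma_2), \log(\sigma_2/\sigma_3) \}, \qquad a_y(s) = \log(\varsigma_1/\varsigma_2).
\]
We claim that $a(s) + a_y(s) \to \infty$ as $s \to \infty$ in the support of $\chi$.

If not, then there is a sequence of distinct elements $s_n$ along which $\sigma_2/\sigma_3$ and $\varsigma_1/\varsigma_2$ are bounded. Since $\varsigma_2 \leq \sigma_2$, the ratio $\varsigma_1/\sigma_3$ is also bounded. Let $h \in \Gamma_y$ act on the line $y$ by the scalar $c$. Then $h - c$ factors through $\R^3/y$, so
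\[
\| s_n^{-1}hs_n \| \leq |c| + \| h - c \| \, \varsigma_1/\sigma_3
\]
is bounded. By discreteness, we may pass to a subsequence along which $s_n^{-1}h_1s_n$ and $s_n^{-1}h_2s_n$ are constant. The elements $s_ns_1^{-1}$ then centralize $\langle h_1, h_2 \rangle$, so this centralizer is infinite. A torsion subgroup of $G$ is relatively compact by Schur's theorem, so the centralizer contains an element of infinite order. Together with $h_1$ and $h_2$, it generates $\Z \times \F_2$. This contradiction proves the claim.

Let $\beta_s$ be the image under $s$ of the rotation invariant probability measure on $\cF$. Let $\beta_s^y$ be the law of the flag $(y, \overline{y \, (sy')})$, where $y'$ is uniform in $Y$. The measure $\beta_s$ concentrates as $a(s) \to \infty$, and $\beta_s^y$ concentrates as $a_y(s) \to \infty$. Both families satisfy the domination required in the observation above. For $f \in C(\cF)$, set
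\[
\Theta_y(f)(s) = \chi(s) \, \frac{a(s)\beta_s(f) + a_y(s)\beta_s^y(f)}{1 + a(s) + a_y(s)}.
\]
Replacing $s$ by $st$ changes $a$ and $a_y$ by bounded amounts. By the claim, it therefore changes the two weights by quantities that tend to $0$ at infinity. Moreover, along any sequence in the support of $\chi$ on which one of the weights stays away from $0$, the corresponding measures concentrate. Hence $\Theta_y(f) \in \bS(\Gamma)$, and restricting to $W$ gives a u.c.p.\ map. Finally, $\beta_{hs} = h\beta_s$ and $\beta_{hs}^{hy} = h\beta_s^y$, while $a(hs) - a(s)$ and $a_{hy}(hs) - a_y(s)$ are bounded in $s$. This gives equivariance.
\end{proof}

\begin{thm}\label{thm:sl3tame}
A discrete subgroup $\Gamma < \SL_3(\R)$ that does not contain $\Z \times \F_2$ is tame.
\end{thm}
\begin{proof}
We know that $\Gamma$ is exact. Let $\pi$ be a nonzero cyclic representation of $\bS(\Gamma) \rtimes_r \Gamma$, and let $N$ be the von Neumann algebra it generates. By Lemma~\ref{lem:perm}(\ref{item:summand}), it suffices to find a nonzero tame summand of $N$. Note that $\Gamma$-invariant elements of the abelian algebra $\pi(\bS(\Gamma))''$ are central in $N$.

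Suppose that $\pi(c_0\Gamma) \neq 0$. Then $z = \sum_s \pi(1_{\{s\}})$ is a nonzero central projection. With $\beta_s$ as in the previous proof, $f \mapsto \sum_s \beta_s(f)\pi(1_{\{s\}})$ is an equivariant u.c.p.\ map from $C(\cF)$ to $Nz$. So $Nz$ is tame by Lemma~\ref{lem:flag}.

Now suppose that $\pi(c_0\Gamma) = 0$, so that $\pi(\theta)$ is central. Changing the embedding of $\Gamma$ by $g \mapsto (g^T)^{-1}$ replaces $\theta$ by $1 - \theta$. After doing this if necessary, and passing to a summand, we may assume that $\pi(\theta) \geq 1/2$. By exactness, $\pi$ factors through $C(W) \rtimes_r \Gamma$. By (\ref{eq:boundarymap}), it then gives a representation of $\cA = C(Y) \rtimes_r \Gamma$, which we also denote by $\pi$.

Let $\nu$ be a convex combination, with positive coefficients, of all translates of the spectral measure of a cyclic vector. Then $\nu$ is quasi-invariant, and $\pi$ extends to a normal equivariant embedding of $L^\infty(Y, \nu)$ into $\pi(\bS(\Gamma))''$. In particular, each invariant set of positive measure gives a nonzero summand of $N$.

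If $\nu$ has an atom, let $\mathcal O$ be its orbit and let $\Theta_y$ be as in Lemma~\ref{lem:atoms}. Then
\[
f \mapsto \sum_{y \in \mathcal O} \pi(1_{\{y\}}) \pi(\Theta_y(f))
\]
is an equivariant u.c.p.\ map from $C(\cF)$ to $N\pi(1_{\mathcal O})$. This summand is tame by Lemma~\ref{lem:flag}.

If $\nu$ has no atoms, let $E$ be given by Theorem~\ref{thm:measure}. In case (\ref{item:amen}), we get an equivariant u.c.p.\ map $C(\cF) \to L^\infty(E, \nu) \subset N\pi(1_E)$, and Lemma~\ref{lem:flag} applies again. In case (\ref{item:full}), put $z = \pi(1_{\Gamma E})$. The vectors $\xi$ for which $\nu_\xi$ is bounded by a multiple of $\nu_{|E}$ are $\delta$-full, and they are dense in the range of $\pi(1_E)$. Their translates span a dense subspace of the range of $z$. So $\pi(\cA)''z$ is tame by Theorem~\ref{thm:full}, and hence $Nz$ is tame by Lemma~\ref{lem:perm}(\ref{item:ucp}).
\end{proof}

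\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $\Gamma$ be tame. If an inclusion $P \subset L\Gamma$ is not properly proximal, then $P$ has a nonzero amenable summand by Proposition~\ref{prop:dich}. If $A \subset L\Gamma$ is diffuse, then the state in (P3) is faithful on $A' \cap L\Gamma$, so the same proposition shows that $A' \cap L\Gamma$ is amenable. The last assertion follows from Lemma~\ref{lem:perm}(\ref{item:nuc}) and Theorem~\ref{thm:sl3tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (\ref{item:noprod}) implies (\ref{item:dich}) and (\ref{item:solid}), by Theorem~\ref{thm:tame} and (P1). Conversely, $L(\Z \times \F_2)$ is not solid and has no amenable summand. It is not properly proximal, by (P2), since $\Z \times \F_2$ is inner amenable. So (\ref{item:dich}) and (\ref{item:solid}) both fail for any group that contains $\Z \times \F_2$.
\end{proof}

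\begin{proof}[Proof of Corollary~\ref{cor:sl3}]
Suppose that $s \in \SL_3(\Z)$ has a non-solvable centralizer. By the Jordan normal form, $s$ is diagonalizable with a repeated eigenvalue. Its eigenvalues are then rational, hence equal to $\pm 1$, and so $s^2 = 1$. Thus $\SL_3(\Z)$ and its subgroup $\SL_2(\Z)$ satisfy (\ref{item:noprod}). For $n \geq 4$, the group $\SL_n(\Z)$ contains $\SL_2(\Z) \times \SL_2(\Z)$, and the previous proof shows that (\ref{item:dich}) and (\ref{item:solid}) fail.

The algebra $L(\SL_3(\Z))$ is a nonamenable solid II$_1$ factor, and so it is prime. If $\Lambda$ is nonamenable, then $L\Lambda$ has no amenable summand. If moreover $L\Lambda \subset L(\SL_3(\Z))$, then $L\Lambda$ is properly proximal. By (P2), $\Lambda$ is then properly proximal, and hence not inner amenable.
\end{proof}

\begin{rem}
Both alternatives in Theorem~\ref{thm:main} occur for lattices. Let $g \mapsto \bar g$ denote Galois conjugation in $\Q(\sqrt2)$. By the Borel-Harish-Chandra theorem, $\{ g \in \SL_3(\Z[\sqrt2]) \mid \bar g^Tg = 1 \}$ is a lattice in $\SL_3(\R)$, and its elements of block form $\diag(g_0, 1)$ form a lattice in $\SL_2(\R)$. The latter commutes with $\diag(u, u, u^{-2})$, where $u = 3 + 2\sqrt2$. So this lattice contains $\Z \times \F_2$, although it is measure equivalent to $\SL_3(\Z)$. Thus neither the dichotomy nor the solidity of $L\Gamma$ is invariant under measure equivalence. Biexactness is invariant \cite{Sa09}, and this also shows that the tame group $\SL_3(\Z)$ is not biexact.
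\end{rem}

\end{document}
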